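\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\hh}{\hat{h}}
\newcommand{\rM}{\mathrm{M}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ordRes}{\operatorname{ordRes}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\can}{\operatorname{can}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ev}{\operatorname{ev}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
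\newtheorem{mainth}{Theorem}
\newtheorem{maincoro}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Uniform boundedness up to few isogeny classes]
{Uniform boundedness in dynamics on projective spaces
up to subpolynomially many isogeny classes}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the Morton--Silverman uniform boundedness conjecture and the
dynamical Lang conjecture for endomorphisms $f$ of $\bP^N$,
unconditionally and in every dimension. For every $\varepsilon>0$, we
show that the pairs $(f,x)$ defined over number fields of bounded
degree, where $f$ has moduli height at most $\log X$ and $x$ is
preperiodic or has small canonical height, fall into $O(X^\varepsilon)$
classes under invariant finite correspondences of bounded degree.
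Consequently, on a dense Zariski open subset of the moduli space, the
bounds predicted by both conjectures hold for all but $O(X^\varepsilon)$
conjugacy classes. The bounds and the open subset depend on
$\varepsilon$. The proof combines the determinant method with a
rigidity theorem for points of canonical height zero over function
fields. For $N=1$, we use Rumely's resultant function to make the bound
on orbit lengths polynomial in $1/\varepsilon$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\Qb$ be the algebraic closure of $\bQ$ in $\bC$, and let $h$ be the
absolute logarithmic Weil height. Fix integers $N\ge1$ and $d>1$. An
endomorphism of $\bP^N$ of degree $d$ is given by $N+1$ forms of degree
$d$ with non-zero resultant $\Res$. These endomorphisms form the
complement
\[
 \End=\End_d^N\subset\bP^m
\]
of a hypersurface in the projective space of coefficients. The group
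$\PGL_{N+1}$ acts on $\End$ by conjugation with finite stabilizers, and
there is an affine geometric quotient $q:\End\to\rM$ over $\bQ$
(\cite{Levy11,PST09}). We embed $\rM$ in an affine space over $\bQ$, and
call $h_{\rM}(f):=h(q(f))$ the {\itshape moduli height} of $f$. The
{\itshape canonical height} of $x\in\bP^N(\Qb)$ is
\[
 \hh_f(x):=\lim_{j\to\infty}d^{-j}h(f^j(x)).
\]
It vanishes exactly when $x$ is {\itshape preperiodic}, that is, when
the orbit $\{f^j(x):j\ge0\}$ is finite (\cite{CS93}).

Morton and Silverman \cite{MS94} conjectured that the number of
preperiodic points of $f\in\End(K)$ in $\bP^N(K)$, for a number field
$K$, is bounded in terms of $N$, $d$, and $[K:\bQ]$. It is equivalent to
bound the lengths of the finite orbits. For $N=1$, Silverman's dynamical
Lang conjecture \cite[Conjecture 4.98]{Silverman07} predicts that the
other rational points have canonical height at least a constant multiple
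of both $h_{\rM}(f)$ and the logarithm of the norm of the minimal
resultant of $f$. The minimal resultant is governed place by place by
Rumely's function $\ordRes_f$ on the Berkovich projective line
\cite{Rumely15}, which Okuyama \cite{Okuyama20} expressed in terms of the
hyperbolic metric. Here we turn from that local theory to the two global
conjectures.

In dimension one, bounds depending on the number of places of bad
reduction are due to Benedetto \cite{Benedetto07} and Looper
\cite{Looper19} for polynomials and to Yap \cite{Yap25} for rational
functions. Looper \cite{Looper21} deduced both conjectures for
polynomials from a generalization of the $abc$ conjecture; for
unicritical polynomials, see also \cite{RZhang26}. Statistical results
for polynomials and for one-parameter families were obtained by Le
Boudec--Mavraki \cite{LBM21}, Olechnowicz \cite{Olechnowicz23}, and Lee
\cite{Lee26}. The case $N>1$ contains the torsion conjecture for abelian
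varieties (Fakhruddin \cite{Fakhruddin03}); for a sparsity result in
that direction on Hilbert modular varieties, see \cite{Memarian26}.

Our aim is to show that, in every dimension, long finite orbits and
infinite orbits of small height come from only subpolynomially many
dynamical systems. We do not prove either conjecture itself, because our
bounds depend on the exponent $\varepsilon$ allowed for the exceptions.
Throughout, $\bN=\{1,2,\ldots\}$ and $X\ge3$, and implied constants are
independent of $X$.

\subsection{Isogenies and the sparsity of small orbits}
A {\itshape marked map} is a pair $(f,x)\in(\End\times\bP^N)(\Qb)$. For
$D\in\bN$ and $\delta>0$, let $\cE(D,X,\delta)$ be the set of all marked
maps satisfying
\[
 [\bQ(f,x):\bQ]\le D,\qquad h_{\rM}(f)\le\log X,\qquad
 \hh_f(x)\le\delta\log X.
\]
The last condition is automatic when $x$ is preperiodic.

For $N>1$, one small orbit can be shared by many maps. For example,
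$[2:1:0]$ has canonical height $\log2$ for every
\begin{equation}\label{eq:example}
 f_t([x:y:z])=[x^2+tz^2:y^2:z^2],\quad t\in\bQ,
\end{equation}
and the number of conjugacy classes of those $f_t$ with
$h_{\rM}(f_t)\le\log X$ grows like a positive power of $X$. The following
notion identifies such marked maps. The {\itshape degree} of a Zariski
closed subset of a product of projective spaces is the sum of the
degrees, with respect to $\cO(1,\ldots,1)$, of all its irreducible
components over $\Qb$.

\begin{definition}
Marked maps $(f,x)$ and $(f',x')$ are $B$-{\itshape isogenous} if there
is a closed subset $\Gamma\subset\bP^N\times\bP^N$ of degree at most $B$
such that $(x,x')\in\Gamma$, that $(f\times f')(\Gamma)\subset\Gamma$,
and that both projections $\Gamma\to\bP^N$ have finite fibers.
\end{definition}

This relation is unchanged when either marked map is conjugated by an
element of $\PGL_{N+1}(\Qb)$. Our main result reads as follows.

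\begin{mainth}\label{th:main}
For every $D\in\bN$ and every $\varepsilon\in(0,1]$, there is
$B=B(N,d,D,\varepsilon)$ such that for every $X$, the set $\cE(D,X,1/B)$
can be partitioned into $O(X^\varepsilon)$ classes, in each of which any
two marked maps are $B$-isogenous.
\end{mainth}

If the orbit of $x$ has more than $B$ points, then $\Gamma$ has positive
dimension. Thus every long orbit in $\cE(D,X,1/B)$ lies on a
positive-dimensional invariant closed set of bounded degree, on which
the dynamics is in finite correspondence with a subsystem of one of
$O(X^\varepsilon)$ maps.

\subsection{Uniform boundedness outside $O(X^\varepsilon)$ maps}
The proof of Theorem \ref{th:main} also gives statements about
individual conjugacy classes.

\begin{maincoro}\label{th:open}
For every $D\in\bN$ and every $\varepsilon\in(0,1]$, there are $B$ and a
conjugation invariant dense Zariski open subset $U\subset\End$ with the
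following property. For every $X$, there is a set
$\Sigma\subset\rM(\Qb)$ of $O(X^\varepsilon)$ points such that for every
$(f,x)\in\cE(D,X,1/B)$ with $q(f)\notin\Sigma$,

{\rm(i)} the point $x$ lies in a closed subset $Y\subsetneq\bP^N$ of
degree at most $B$ satisfying $f(Y)\subset Y$, and

{\rm(ii)} if $f\in U$, then the orbit of $x$ has at most $B$ points.
\end{maincoro}

Special families may lie outside $U$. For them, the only obstruction is
the one seen in \eqref{eq:example}. Isotriviality is recalled in
Subsection \ref{sec:periodic}.

\begin{maincoro}\label{th:family}
Let $S\subset\End$ be a closed subset defined over $\bQ$. Suppose that
for every irreducible curve in $S_{\Qb}$, the endomorphism at its
geometric generic point has no isotrivial periodic subvariety of
positive dimension, $\bP^N$ itself included. Then for every $D\in\bN$
and every $\varepsilon\in(0,1]$, there is $B$ such that all but
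$O(X^\varepsilon)$ maps $f\in S(\Qb)$ with $h(f)\le\log X$ have the
following property: every $x$ with $[\bQ(f,x):\bQ]\le D$ and
$\hh_f(x)\le(\log X)/B$ has at most $B$ points in its orbit.
\end{maincoro}

\subsection{Rigidity of sections of canonical height zero}
The isogenies in Theorem \ref{th:main} come from families over curves.

\begin{definition}
A {\itshape family} $(C,f)$ consists of a smooth connected projective
curve $C$ over $\Qb$ and a morphism $f:C\to\bP^m$, $a\mapsto f_a$, such
that $C^\circ:=f^{-1}(\End)\neq\emptyset$. Its {\itshape complexity} is
the maximum of the genus of $C$ and $\deg f:=\deg f^*\cO(1)$. A
{\itshape section} is a morphism $s:C\to\bP^N$, and
$\deg s:=\deg s^*\cO(1)$. We write $f(s)$ for the section extending
$a\mapsto f_a(s(a))$, and set
$\hh_f(s):=\lim_{j\to\infty}d^{-j}\deg f^j(s)$.
\end{definition}

\begin{mainth}\label{th:rigid}
For every $\Delta\ge1$, there are $\gamma(\Delta)>0$ and $B_0(\Delta)$
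such that for every family $(C,f)$ of complexity at most $\Delta$,

{\rm(i)} every section $s$ with $\hh_f(s)\le\gamma(\Delta)$ satisfies
$\hh_f(s)=0$, and

{\rm(ii)} for any $a,b\in C^\circ$, the set
\[
 \Gamma_{a,b}:=\{(s(a),s(b)):s\text{ is a section with }\hh_f(s)=0\}
\]
is Zariski closed in $\bP^N\times\bP^N$, has degree at most
$B_0(\Delta)$, is mapped into itself by $f_a\times f_b$, and has finite
fibers over both factors.
\end{mainth}

Sections of height zero were studied by Baker \cite{Baker09},
Chatzidakis--Hrushovski \cite{CH08}, and Gauthier--Vigny \cite{GV19}.
For a fixed family, the gap in (i) is due to Y.~Zhang \cite{YZhang24},
and our Noetherian argument is a relative version of that result. What
we need in (ii) is closedness and finiteness at {\itshape every} point of
$C^\circ$, with a uniform degree, since the points $a,b$ will be
dictated by arithmetic.

\subsection{A polynomial bound in dimension one}
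For $N>1$, our proof gives no explicit dependence of $B$ on
$\varepsilon$. For $N=1$, we can replace Theorem \ref{th:rigid} by an
estimate for $\ordRes_f$ (Lemma \ref{th:ordres}).

\begin{mainth}\label{th:line}
Let $N=1$ and $D\in\bN$. There is $\kappa=\kappa(d,D)$ such that for
every $\varepsilon\in(0,1]$, some integer $J\le(2/\varepsilon)^\kappa$
has the following property. For every $X$, there is a set
$\Sigma\subset\rM(\Qb)$ of $O(X^\varepsilon)$ points such that for every
$(f,x)\in\cE(D,X,d^{-J})$ with $q(f)\notin\Sigma$, the orbit of $x$ has
at most $J$ points.
\end{mainth}

\begin{remark}
The passage from large degrees of subvarieties to $O(X^\varepsilon)$
bounds is due to Ellenberg--Lawrence--Venkatesh \cite{ELV21}; see also
Brunebarbe--Maculan \cite{BM22}. They count integral points, and raise
degrees by passing to \'etale covers. We impose no integrality, and raise
degrees by passing to the graph of $(f,x)\mapsto f^J(x)$. This increases
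the heights of our points only by a factor independent of $J$.
\end{remark}

\subsection{Organization of the paper}
Section \ref{sec:background} collects the results we quote. In Section
\ref{sec:main}, we deduce Theorem \ref{th:main} and its corollaries from
Theorem \ref{th:rigid}, which is proved in Section \ref{sec:rigid}. In
Section \ref{sec:line}, we prove Theorem \ref{th:line}.

\section{Background}\label{sec:background}

The constants $c_0,c_1,c_2,c_3\ge1$ below depend only on $N$ and $d$ (and
on the fixed embedding of $\rM$).

\subsection{Heights and degrees}
The Nullstellensatz and a telescoping sum give
\begin{equation}\label{eq:CS}
 |\hh_f(x)-h(x)|\le c_0(h(f)+1),\qquad
 |\hh_f(s)-\deg s|\le c_0(\deg f+1)
\end{equation}
for every marked map $(f,x)$, and for every family $(C,f)$ and section
$s$, respectively (see \cite[Theorem 3.1]{CS93}).

Projection from a product of projective spaces to one factor does not
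increase the degree of a closed subset. Indeed, let $Y$ be irreducible of
dimension $e$, with image $Y'$ of dimension $e'$. Let $H$ be the class of
$\cO(1,\ldots,1)$ and $H_1$ the hyperplane class of that factor. Then
$H_1^{e'}H^{e-e'}Y$ is a positive integer multiple of $\deg Y'$, and it
is at most $H^eY$ since $H_1$ and $H-H_1$ are nef.

\subsection{The determinant method}
The following theorem of Broberg builds on \cite{BP89,HB02}. We use the
form stated in \cite[\S2]{ELV21}.

\begin{theorem}[\cite{Broberg04}]\label{th:broberg}
Let $Z\subset\bP^M_{\bQ}$ be an integral closed subscheme of dimension
$e\ge1$ and degree $\Lambda$, and let $T\ge1$. Then the points
$y\in Z(\bQ)$ with $h(y)\le\log T$ are contained in
$O_{M,\Lambda}\bigl(T^{(e+2)/\Lambda^{1/e}}\bigr)$ divisors on $Z$, each
defined over $\bQ$ and of degree $O_{M,\Lambda}(1)$.
\end{theorem}

\subsection{Periodic points and periodic subvarieties}\label{sec:periodic}
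An endomorphism $g$ of a projective variety is {\itshape polarized} if
$g^*L\simeq L^{\otimes e}$ for some ample $L$ and some $e>1$. Such a $g$
is finite, and each of its iterates has finitely many fixed points. If
$Y\ne\emptyset$ is closed and $g(Y)\subset Y$, then $g$ maps the set of
top-dimensional components of $Y$ to itself, so one of them is periodic.

\begin{theorem}[{\cite[Theorem 5.1]{Fakhruddin03}, \cite{Fakhruddin14}}]
\label{th:fakh}
{\rm(i)} The periodic points of a polarized endomorphism of an
irreducible projective variety over $\Qb$ are Zariski dense. In
particular, a set $Y$ as above contains a periodic point, and contains
infinitely many if $\dim Y>0$.

{\rm(ii)} The endomorphism at the geometric generic point of $\End$ has
no periodic irreducible subvariety $Y$ with $0<\dim Y<N$.
\end{theorem}

\begin{theorem}[\cite{SS74}]\label{th:SS}
Let $g$ be a $C^1$ self-map of a manifold, and let $p$ be an isolated
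fixed point of $g^n$ for every $n\in\bN$. Then the fixed point indices of
$g^n$ at $p$ are bounded independently of $n$.
\end{theorem}

A periodic subvariety over a function field is {\itshape isotrivial} if
its normalization, with the induced iterate and polarization, becomes
constant after a finite base change (see \cite{GV19}). For a family
$(C,f)$, if $\bP^N$ itself is isotrivial, then $q\circ f$ is constant on
$C^\circ$.

\begin{theorem}[{\cite[Theorem A and its corollary]{GV19}}]\label{th:GV}
Let $(C,f)$ be a family such that $q\circ f$ is non-constant. Then the
sections $s$ with $\hh_f(s)=0$ are not Zariski dense in $\bP^N$ over
$\Qb(C)$. They are finite in number if there is no isotrivial periodic
subvariety of positive dimension.
\end{theorem}

\subsection{The resultant function and the Green function}\label{sec:berk}
This subsection is used only in Section \ref{sec:line}. Let $K$ be an
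algebraically closed field, complete for a non-trivial non-archimedean
absolute value, and let $f\in K(z)$ have degree $d$. As in
\cite{Okuyama20}, we write $\sP^1$ for the Berkovich projective line,
$\cS_{\can}$ for the Gauss point, $\rho$ for the hyperbolic metric on
$\sH^1=\sP^1\setminus\bP^1(K)$, and $\cS\wedge\cS'$ for the point at which
the paths from $\cS_{\can}$ to $\cS$ and to $\cS'$ separate.

Let $F=(F_0,F_1)$ be a {\itshape minimal} homogeneous lift of $f$, that
is, one whose largest coefficient has absolute value $1$. Set
\[
 r:=-\log|\Res F|=\ordRes_f(\cS_{\can}).
\]
The value of $\ordRes_f$ at any other type II point is computed in the
same way, in a coordinate in which that point is $\cS_{\can}$. The
minimum of $\ordRes_f$ is attained at a type II point (\cite{Rumely15},
\cite[Corollary 3]{Okuyama20}). The function $\log\|F\|-d\log\|\cdot\|$,
where $\|\cdot\|$ is the maximum norm, induces a continuous function
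$T_F$ on $\sP^1$. By \cite[\S3 and \S7]{Okuyama20},
\begin{equation}\label{eq:TF}
 T_F(\cS)=-\int_{\sP^1}\rho(\cS_{\can},\cS\wedge\cdot)\,
 \rd(f^*\delta_{\cS_{\can}}),\qquad -r\le T_F\le0.
\end{equation}

Set $u:=\sum_{i\ge0}d^{-i-1}T_F\circ f^i$. The Arakelov--Green function
of $f$ is
\[
 g_f(\cS,\cS'):=\rho(\cS_{\can},\cS\wedge\cS')+u(\cS)+u(\cS')
 +\frac{r}{d(d-1)}.
\]
It is independent of the coordinate. Let $\mu_f$ be the equilibrium
measure of $f$. The energy pairing
$\langle\sigma,\sigma'\rangle:=\iint\rho(\cS_{\can},\cdot\wedge\cdot)\,
\rd\sigma\,\rd\sigma'$ is positive semidefinite on signed measures of
mass zero with continuous potentials, and
\begin{equation}\label{eq:energy}
 g_f(\cS,\cS')=\langle\delta_{\cS}-\mu_f,\delta_{\cS'}-\mu_f\rangle
 \ \text{ on }\sH^1\times\sH^1,\qquad
 \langle f^*\sigma,f^*\sigma\rangle=d\langle\sigma,\sigma\rangle.
\end{equation}
For a family $(C,f)$ with $N=1$, each $v\in C(\Qb)$ gives an absolute
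value $e^{-\ord_v}$ on $\Qb(C)$, and hence a Green function $g_{f,v}$.
For distinct sections $s,s'$, the product formula gives
\begin{equation}\label{eq:global}
 \sum_vg_{f,v}(s,s')=\hh_f(s)+\hh_f(s').
\end{equation}
For these facts, see \cite[\S10.2]{BR10} and \cite{FR06}.

\section{Proof of Theorem \ref{th:main}}\label{sec:main}

We begin with three lemmas.

\begin{lemma}\label{th:normal}
Every marked map $(f,x)$ is conjugate to a marked map $(f',x')$ such that
\[
 [\bQ(f',x'):\bQ]\le c_1[\bQ(f,x):\bQ]\quad\text{and}\quad
 h(f')\le c_1\max\{1,h_{\rM}(f)\}.
\]
\end{lemma}

\begin{proof}
Let $\rM'\subset\rM$ be an integral closed subscheme over $\bQ$. Choose a
closed point in the fiber of $q$ over the generic point of $\rM'$, and
let $S'\subset\End$ be its closure. Over a small enough dense affine open
subset $U'\subset\rM'$, the variety $S'$ is finite and surjective, and
lies in one affine chart of $\bP^m$. Its affine coordinates then satisfy
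fixed monic equations over $\cO(U')$. Hence, if $q(f)\in U'$, there is
$f'$ with $q(f')=q(f)$ that has bounded degree over $\bQ(f)$ and
satisfies $h(f')\ll\max\{1,h_{\rM}(f)\}$. By Noetherian induction, this
holds for every $f$.

The elements of $\PGL_{N+1}(\Qb)$ conjugating $f$ to $f'$ form a
non-empty set that is Galois stable over $\bQ(f,f')$. This set is a fiber
of the quasi-finite morphism $\PGL_{N+1}\times\End\to\End\times\End$, so
its cardinality is bounded. Hence its elements have bounded degree over
$\bQ(f,f')$. Let $x'$ be the image of $x$ under one of them.
\end{proof}

The next lemma follows the induction in \cite{ELV21,BM22}. It is
essential that the degree bound be independent of $V$.

\begin{lemma}\label{th:cover}
For any $n,D\in\bN$, there is $\kappa_0=\kappa_0(n,D)$ with the following
property. Let $V\subset\bP^M$ be a closed subset defined over $\bQ$ with
$\dim V\le n$, and let $\eta\in(0,1]$ and $T\ge1$. Then the points
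$y\in V(\Qb)$ with $[\bQ(y):\bQ]\le D$ and $h(y)\le\log T$ are covered by
$O_{V,n,D,\eta}(T^\eta)$ irreducible closed subsets of $V_{\Qb}$, each of
degree at most $(2/\eta)^{\kappa_0}$.
\end{lemma}

\begin{proof}
Suppose first that $D=1$, and set $\Lambda_0:=(n(n+2)/\eta)^n$. Start
with the $\bQ$-irreducible components of $V$. If a member $Z$ has
dimension $e\ge1$ and degree $\Lambda>\Lambda_0$, then
$(e+2)/\Lambda^{1/e}\le\eta/n$. We replace such a $Z$ by the
$\bQ$-irreducible components of the $O(T^{\eta/n})$ divisors given by
Theorem \ref{th:broberg}. At each stage, all degrees and implied
constants are bounded in terms of $V,n,\eta$. After $n$ stages, there are
$O(T^\eta)$ members, each of which has degree at most $\Lambda_0$ or is a
closed point. Discard the non-rational closed points, and split the other
members into their components over $\Qb$. This settles the case $D=1$.

In general, we treat the points of degree exactly $k$, for each $k\le D$.
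Let $\sigma:(\bP^M)^k\to\bP^{M'}$ be the morphism that multiplies $k$
linear forms. Its fibers are the orbits of the symmetric group, and
$\sigma^*\cO(1)=\cO(1,\ldots,1)$. If $y_1,\ldots,y_k$ are the conjugates
of $y$, then $\sigma(y_1,\ldots,y_k)$ is a rational point of
$\sigma(V^k)$ of height at most $k\log T+O(1)$. Apply the first case to
$\sigma(V^k)$, with $kn$ and $\eta/k$ in place of $n$ and $\eta$. These
rational points are then covered by $O(T^\eta)$ irreducible closed sets
$Z'$ of degree at most $\Lambda_1:=(k^2n(kn+2)/\eta)^{kn}$.

Choose a component $Z''$ of $\sigma^{-1}(Z')$ mapping onto $Z'$. Then
$Z''\subset V^k$ and $\deg Z''\le k!\Lambda_1$, and the permutations of
$Z''$ cover $\sigma^{-1}(Z')$. So the projections of the sets $Z''$ to
the $k$ factors cover our points, and they have degree at most
$k!\Lambda_1$.
\end{proof}

\begin{lemma}\label{th:curve}
Any two distinct points $y,y'$ of an irreducible closed set
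$Z\subset\bP^M_{\Qb}$ lie on an irreducible curve in $Z$ of degree at
most $2^{\dim Z}\deg Z$.
\end{lemma}

\begin{proof}
Suppose that $\dim Z\ge2$. The quadrics through $y,y'$ have no other base
point, and they define a map that is injective off the line through
$y,y'$. By Bertini's theorem, a general such quadric $Q$ meets
$Z\setminus\{y,y'\}$ in an irreducible set. Every component of $Z\cap Q$
has dimension $\dim Z-1\ge1$, so $Z\cap Q$ is irreducible. It contains
$y,y'$ and has degree at most $2\deg Z$. We conclude by induction on
$\dim Z$.
\end{proof}

Set $c_2:=3+4c_0$.

\begin{proposition}\label{th:key}
For every $D\in\bN$, there is $\kappa_1=\kappa_1(N,d,D)$ with the
following property. Let $S\subset\End$ be a closed subset defined over
$\bQ$, let $\varepsilon\in(0,1]$ and $J\in\bN$, and set
$\Delta:=(2/\varepsilon)^{\kappa_1}$. Then the marked maps $(f,x)$
satisfying
\begin{equation}\label{eq:small}
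 f\in S,\quad[\bQ(f,x):\bQ]\le D,\quad h(f)\le\log X,\quad
 \hh_f(x)\le d^{-J}\log X
\end{equation}
can be partitioned into $O_{S,D,\varepsilon,J}(X^\varepsilon)$ classes as
follows. Any two distinct members of a class are of the form
$(f_a,s(a))$ and $(f_b,s(b))$, where $(C,f)$ is a family of complexity at
most $\Delta$ with $f(C^\circ)\subset S$, the points $a,b$ lie in
$C^\circ$, and $s$ is a section satisfying
\begin{equation}\label{eq:tiny}
 \hh_f(s)\le c_2\Delta\,d^{-J}.
\end{equation}
\end{proposition}

\begin{proof}
Let $V_J$ be the closure of the graph
\[
 \{(f,x,f^J(x)):f\in S,\ x\in\bP^N\}
\]
in $\bP^m\times\bP^N\times\bP^N$, which we embed in $\bP^M$ by the Segre
map. It is defined over $\bQ$, has dimension at most $n:=m+N$, and
coincides with the graph over $\End$. If $(f,x)$ satisfies
\eqref{eq:small}, then $x$ and $f^J(x)$ have canonical height at most
$\log X$. By \eqref{eq:CS}, the point $(f,x,f^J(x))\in V_J$ has height at
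most $c_2\log X$.

Apply Lemma \ref{th:cover} to $V_J$, with $T=X^{c_2}$ and
$\eta=\varepsilon/c_2$. Our points are covered by $O(X^\varepsilon)$
irreducible closed sets $Z\subset V_J$ of degree at most
$\Delta_0:=(2c_2/\varepsilon)^{\kappa_0}$. We form the classes by
assigning each point to one $Z$ containing it. Choose $\kappa_1$ so that
$\Delta\ge(2^n\Delta_0)^2$ for every $\varepsilon\in(0,1]$.

By Lemma \ref{th:curve}, two distinct points in one class lie on an
irreducible curve in $V_J$ of degree at most $2^n\Delta_0$. Its
normalization $C$ has genus at most $\Delta$. The three projections give
a family $(C,f)$ with $f(C^\circ)\subset S$, a section $s$, and the
section $f^J(s)$, and
\[
 \deg f+\deg s+\deg f^J(s)\le2^n\Delta_0\le\Delta.
\]
By \eqref{eq:CS}, we obtain
$d^J\hh_f(s)=\hh_f(f^J(s))\le\Delta+c_0(\Delta+1)\le c_2\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{th:main}$]
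Apply Proposition \ref{th:key} to $S=\End$, with $c_1D$,
$\varepsilon/c_1$, and $X^{c_1}$ in place of $D$, $\varepsilon$, and $X$.
The resulting $\Delta$ is independent of $J$, so we can choose $J$ with
\begin{equation}\label{eq:J}
 c_2\Delta\,d^{-J}\le\gamma(\Delta).
\end{equation}
Set $B:=\max\{d^J,B_0(\Delta),2^N\}$. By Lemma \ref{th:normal}, we can
choose for each member of $\cE(D,X,1/B)$ a conjugate to which the
proposition applies. This partitions $\cE(D,X,1/B)$ into
$O(X^\varepsilon)$ classes.

Take two members of a class. If their chosen conjugates coincide, then
these are $B$-isogenous through the diagonal, which has degree $2^N$.
Otherwise the conjugates are $(f_a,s(a))$ and $(f_b,s(b))$ as in the
proposition. By \eqref{eq:tiny}, \eqref{eq:J}, and Theorem
\ref{th:rigid}(i), we have $\hh_f(s)=0$. By Theorem \ref{th:rigid}(ii),
they are $B$-isogenous through $\Gamma_{a,b}$.
\end{proof}

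\begin{proof}[Proof of Corollary $\ref{th:open}$]
Keep the above $B$ and partition. Let $\Sigma$ be the set of values of
$q$ on those classes on which $q$ is constant. A member of
$\cE(D,X,1/B)$ whose image under $q$ is not in $\Sigma$ shares its class
with a member having a different image. So it is conjugate to
$(f_a,s(a))$, where $(C,f)$ has complexity at most $\Delta$, $q\circ f$
is non-constant, and $\hh_f(s)=0$.

The set $Y:=\pr_1(\Gamma_{a,a})$ is closed, has degree at most $B$,
contains $s(a)$, and satisfies $f_a(Y)\subset Y$. By Theorem \ref{th:GV},
some non-zero form over $\Qb(C)$ vanishes on all sections of height zero.
Scale it so that its coefficients are regular at $a$ and do not all
vanish there. Its value at $a$ is then a non-zero form vanishing on $Y$.
This proves (i).

If the orbit of $s(a)$ has more than $B$ points, then $\dim Y>0$. Hence
$f_a$ has an irreducible periodic subvariety of dimension strictly
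between $0$ and $N$, whose degree and period are at most $B$. Using Chow
varieties, we see that the maps having such a subvariety form a
conjugation invariant constructible subset of $\End$ defined over $\bQ$.
By Theorem \ref{th:fakh}(ii), it omits the generic point. The complement
$U$ of its closure satisfies (ii).
\end{proof}

\begin{proof}[Proof of Corollary $\ref{th:family}$]
Apply Proposition \ref{th:key} to $S$, choose $J$ by \eqref{eq:J}, and
set $B:=\max\{d^J,B_0(\Delta)\}$. Exclude the maps that occur in a class
all of whose members have the same underlying map. There are
$O(X^\varepsilon)$ of them. A marked map satisfying \eqref{eq:small}
whose map is not excluded has the form $(f_a,s(a))$, where
$f:C^\circ\to S$ is non-constant and $\hh_f(s)=0$. By the hypothesis and
Theorem \ref{th:GV}, the set $\Gamma_{a,a}$ is finite, so it has at most
$B$ points. The orbit of $s(a)$ lies in $\pr_1(\Gamma_{a,a})$.
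\end{proof}

\section{Proof of Theorem \ref{th:rigid}}\label{sec:rigid}

Fix an integer $E\ge1+c_0(\Delta+1)$. By \eqref{eq:CS}, in a family of
complexity at most $\Delta$, every section of canonical height at most
$1$ has degree at most $E$. Hence
\begin{equation}\label{eq:zero}
 \hh_f(s)=0\quad\text{if and only if}\quad
 \deg f^j(s)\le E\ \text{ for every }j\ge0.
\end{equation}

{\bfseries (a)} Let us prove (i). Curves of bounded genus, and their
morphisms of bounded degree to a projective space, form bounded families.
So there are a scheme $P$ of finite type over $\Qb$, a smooth projective
family $\mathcal{C}\to P$ of connected curves, and a morphism
$\mathcal{C}\to\bP^m$, whose fibers are families of complexity at most
$\Delta$ and include all of them. Let $H\to P$ be the relative scheme of
morphisms $\mathcal{C}\to\bP^N$ of degree at most $E$ on the fibers. It
is of finite type.

On $\mathcal{C}\times_PH$, substitute the universal section into the
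forms defining $f^j$. This gives $N+1$ sections of a line bundle, whose
degree on the fibers is locally constant on $H$. Their common zero scheme
misses $C^\circ$ in each fiber, so it is finite over $H$, and the length
of its fibers is upper semicontinuous. Since $\deg f^j(s)$ is the degree
of the line bundle minus that length, the sets
\[
 H_k:=\{(C,f,s)\in H:\deg f^j(s)\le E\text{ for }0\le j\le k\}
\]
are closed. They decrease with $k$, so $H_k=H_{k_0}$ for all $k\ge k_0$,
for some $k_0=k_0(\Delta)$. If $\hh_f(s)\le d^{-k_0}$, then
$(C,f,s)\in H_{k_0}$, and so $\hh_f(s)=0$ by \eqref{eq:zero}. Thus (i)
holds with $\gamma(\Delta):=d^{-k_0}$. Moreover, $H_{k_0}$ parametrizes
exactly the sections of height zero.

{\bfseries (b)} Fix $(C,f)$, and let $W_0$ be the corresponding fiber of
$H_{k_0}$. For any $a_1,\ldots,a_\ell\in C^\circ$, we claim that
\[
 \ev:W_0\to(\bP^N)^\ell,\qquad s\mapsto(s(a_1),\ldots,s(a_\ell))
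\]
has closed image.

The image is constructible. So for every point $p$ in its closure, there
are a smooth connected curve $A$, a point $t_0\in A$, and a morphism
$A\setminus\{t_0\}\to W_0$, $t\mapsto s_t$, such that $t\mapsto\ev(s_t)$
extends to $t_0$ with value $p$. For each $j\ge0$, consider the rational
map $(t,a)\mapsto f^j(s_t)(a)$ on the smooth surface $A\times C$. It is
given by a tuple $\Phi_j$ of $N+1$ sections of a line bundle $L_j$, with
finitely many common zeros. The degree of $L_j$ on $\{t\}\times C$ is
independent of $t$, and equals $\deg f^j(s_t)$ for general $t$. Hence
\begin{equation}\label{eq:Lj}
 \deg\bigl(L_j|_{\{t_0\}\times C}\bigr)\le E\quad\text{for every }j\ge0.
\end{equation}

On $A\times C^\circ$, substituting $\Phi_0$ into the forms defining $f^j$
creates no new common zeros. So the resulting tuple agrees locally with
$\Phi_j$ up to a unit. Suppose that $\Phi_0$ vanished at $(t_0,a)$ for
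some $a\in C^\circ$. Then every member of $\Phi_j$ would vanish there to
order at least $d^j$. Some member of $\Phi_j$ is not identically zero on
$\{t_0\}\times C$, so \eqref{eq:Lj} would give $d^j\le E$ for every $j$.
This is impossible.

Let $s_{t_0}$ be the section defined by the restriction of $\Phi_0$ to
$\{t_0\}\times C$. Since $\Phi_0$ does not vanish at any $(t_0,a_i)$, we
have $p=(s_{t_0}(a_1),\ldots,s_{t_0}(a_\ell))$. The section
$f^j(s_{t_0})$ is defined by the restriction of $\Phi_j$, so it has
degree at most $E$ by \eqref{eq:Lj}. Hence $s_{t_0}\in W_0$ by
\eqref{eq:zero}, and the claim holds.

{\bfseries (c)} By (b), the set $\Gamma_{a,b}$ is closed. It is mapped
into itself by $f_a\times f_b$, since $\hh_f(f(s))=d\cdot\hh_f(s)$. As
$(C,f)$, $a$, and $b$ vary, the sets $\Gamma_{a,b}$ are fibers over
$\mathcal{C}\times_P\mathcal{C}$ of the image of the evaluation morphism
\[
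 H_{k_0}\times_P\mathcal{C}\times_P\mathcal{C}\to
 (\mathcal{C}\times_P\mathcal{C})\times\bP^N\times\bP^N.
\]
This image is constructible. So each $\Gamma_{a,b}$ is a union of
boundedly many sets, each open in a closed set cut out by boundedly many
equations of bounded degree. By B\'ezout's inequality, $\deg\Gamma_{a,b}$
is bounded in terms of $N$, $d$, and $\Delta$.

{\bfseries (d)} It remains to show that for every $a\in C^\circ$, the map
$s\mapsto s(a)$ has finite fibers on $W_0$. Two distinct sections of
degree at most $E$ agree at no more than $2E$ points. Choose distinct
points $a_1=a,a_2,\ldots,a_\ell\in C^\circ$, with $\ell=2E+1$. Then $\ev$
is injective. By (b), its image $W$ is closed, and it is mapped into
itself by the polarized endomorphism
$g:=f_{a_1}\times\cdots\times f_{a_\ell}$. By injectivity, the periodic
points of $g$ in $W$ correspond to periodic sections.

Let $W'$ be the set of points of $W$ that lie on a positive-dimensional
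component of a fiber of $\pr_1:W\to\bP^N$. It is closed by the
semicontinuity of fiber dimension, and $g(W')\subset W'$ since $g$ is
finite. Suppose that $W'\neq\emptyset$. By Theorem \ref{th:fakh}(i), it
contains a periodic point $w$, of period $n_0$ say. Set $p:=\pr_1(w)$.
The fiber $W\cap\pr_1^{-1}(p)$ has positive dimension and is mapped into
itself by $g^{n_0}$. By Theorem \ref{th:fakh}(i) again, there are
infinitely many distinct periodic sections $s_1,s_2,\ldots$ with
$s_i(a)=p$.

Given $k\in\bN$, choose a multiple $n$ of $n_0$ such that $f^n(s_i)=s_i$
for $1\le i\le k$. We now work over $\bC$. Take a small closed ball
around $p$ containing no other fixed point of $f_a^n$. For $b\neq a$
close to $a$, the points $s_1(b),\ldots,s_k(b)$ are distinct fixed points
of $f_b^n$ in this ball. The total fixed point index in the ball is the
same for $f_b^n$ as for $f_a^n$, and an isolated fixed point of a
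holomorphic map has positive index. Hence the index of $f_a^n$ at $p$ is
at least $k$. Since $k$ is arbitrary, this contradicts Theorem
\ref{th:SS} applied to $f_a^{n_0}$. Thus $W'=\emptyset$, and the proof is
complete. \qed

\section{Proof of Theorem \ref{th:line}}\label{sec:line}

Let $N=1$. We first work in the setting of Subsection \ref{sec:berk}.
Baker \cite{Baker09} showed that $g_f(\cS,\cS)>0$ on $\sH^1$ unless $f$
has potentially good reduction. We need the following explicit form of
this fact.

\begin{lemma}\label{th:ordres}
For every type {\rm II} point $\cS$, we have
$\ordRes_f(\cS)\le4d^4\,g_f(\cS,\cS)$.
\end{lemma}

\begin{proof}
We may assume that $\cS=\cS_{\can}$. One component of the minimal lift
$F$, say $F_1$, has Gauss norm $1$. Up to a unit, it is a product of $d$
linear forms of norm $1$, which vanish at vectors $p_1,\ldots,p_d$ of
norm $1$. Then
\[
 |\Res F|=\prod_i|F_0(p_i)|=\prod_i\|F(p_i)\|,
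\]
so $T_F\le-r/d$ at some point. By \eqref{eq:TF}, some
$\cS'\in f^{-1}(\cS)$ satisfies $\rho(\cS,\cS')\ge r/d^2$. Hence
$\sigma:=f^*\delta_{\cS}-d\,\delta_{\cS}$ satisfies
\[
 \langle\sigma,\sigma\rangle
 =\iint\rho(\cS,\cdot\wedge\cdot)\,\rd(f^*\delta_{\cS})\,
 \rd(f^*\delta_{\cS})\ge\frac{r}{d^2}.
\]
On the other hand,
$\sigma=f^*(\delta_{\cS}-\mu_f)-d(\delta_{\cS}-\mu_f)$. By
\eqref{eq:energy} and the triangle inequality,
$\langle\sigma,\sigma\rangle\le(\sqrt d+d)^2g_f(\cS,\cS)
\le4d^2g_f(\cS,\cS)$.
\end{proof}

Set $\theta:=1/(40d^4)$. Part (i) below is a cruder form of Baker's bound
\cite{Baker06}, with the dependence on $f$ made explicit.

\begin{lemma}\label{th:local}
{\rm(i)} For any $n\ge2$ and any distinct $x_1,\ldots,x_n\in\bP^1(K)$,
\[
 \frac{1}{n(n-1)}\sum_{i\neq k}g_f(x_i,x_k)\ge-\frac{(4d+2)r}{\sqrt n}.
\]

{\rm(ii)} Suppose that $R:=\min\ordRes_f>0$. Then $\bP^1(K)$ can be
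partitioned into $O_d(1)$ subsets so that $g_f(x,y)\ge4\theta R$ for any
distinct $x,y$ in the same subset.
\end{lemma}

\begin{proof}
For $j\in\bN$, let $\cT_j$ be the tree spanned by $\cS_{\can}$ and
$f^{-j}(\cS_{\can})$, and let $\tau:\sP^1\to\cT_j$ be the retraction. Set
\[
 u_j:=\sum_{i=0}^{j-1}d^{-i-1}T_F\circ f^i,\qquad
 \nu_j:=d^{-j}(f^j)^*\delta_{\cS_{\can}}.
\]
By \eqref{eq:TF}, we have $-r\le u\le u_j\le0$ and $u_j-u\le d^{-j}r$.
The Laplacian of $u_j$ is $\nu_j-\delta_{\cS_{\can}}$, so
\[
 u_j(\cS)=u_j(\cS_{\can})-\int_{\sP^1}\rho(\cS_{\can},\cS\wedge\cdot)\,
 \rd\nu_j.
\]
Hence $u_j=u_j\circ\tau$, and $u_j$ and $u$ are $1$-Lipschitz on
$(\sH^1,\rho)$. Evaluating at the points of $f^{-j}(\cS_{\can})$, we also
see that $\rho(\cS_{\can},\cdot)\le d^jr$ on $\cT_j$. It follows that for
distinct $x,y\in\bP^1(K)$,
\begin{equation}\label{eq:retract}
 g_f(x,y)\ge g_f(\tau(x),\tau(y))-2d^{-j}r,\qquad
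 g_f(\tau(x),\tau(x))\le2d^jr.
\end{equation}

(i) By \eqref{eq:energy}, $\sum_{i,k}g_f(\tau(x_i),\tau(x_k))\ge0$. So by
\eqref{eq:retract}, the average in (i) is at least
$-2d^jr/(n-1)-2d^{-j}r$. Choose $j$ with $\sqrt n\le d^j<d\sqrt n$.

(ii) Choose a coordinate in which $r=R$, and let $j$ be the least integer
with $d^{-j}\le\theta$. The tree $\cT_j$ is a union of at most $d^j$
segments of length at most $d^jR$. So it is covered by $O_d(1)$ balls of
$\rho$-radius $\theta R$ centered at type II points. We partition
$\bP^1(K)$ by assigning each $x$ to a ball containing $\tau(x)$. The
function $g_f$ is $2$-Lipschitz in each variable on $\sH^1$. Hence, if
$x\ne y$ are assigned to the ball with center $\cS$, then
\eqref{eq:retract} and Lemma \ref{th:ordres} give
\[
 g_f(x,y)\ge g_f(\cS,\cS)-6\theta R\ge10\theta R-6\theta R=4\theta R.
 \qedhere
\]
\end{proof}

The next lemma follows the pigeonhole method of
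\cite{Benedetto07,Baker09}. Yap \cite{Yap25} obtained bounds that are
sharper in the number of bad places, with ineffective constants.

\begin{lemma}\label{th:count}
Let $(C,f)$ be a family such that $\deg f\le\Delta$ and $q\circ f$ is
non-constant. Then at most $c_3\Delta^2$ sections $s$ satisfy
$\hh_f(s)\le1/c_3$.
\end{lemma}

\begin{proof}
Fix $e_0=e_0(d)\in\bN$ such that each coordinate of $q$ is of the form
$I/\Res^{e_0}$, for a form $I$ over $\bQ$. One of these coordinates is
non-constant on $C$, so it has a pole $v_0$. This coordinate is invariant
under conjugation, and $|I|_{v_0}\le1$ on minimal lifts. Hence
$\min\ordRes_f\ge1/e_0$ at $v_0$. In the given coordinate of $\bP^1$, the
numbers $r=r_v$ satisfy $\sum_vr_v=2d\deg f\le2d\Delta$, since $\Res$ is
a form of degree $2d$ on $\bP^m$.

Let $s_1,\ldots,s_n$, with $n\ge2$, be distinct sections of canonical
height at most $\theta/e_0$ that lie in one subset of the partition in
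Lemma \ref{th:local}(ii) at $v_0$. Average \eqref{eq:global} over all
pairs of them, using Lemma \ref{th:local}(ii) at $v_0$ and Lemma
\ref{th:local}(i) at the other places. We obtain
\[
 \frac{2\theta}{e_0}\ge\frac{4\theta}{e_0}
 -\frac{2d(4d+2)\Delta}{\sqrt n}.
\]
Thus $n=O_d(\Delta^2)$. Since there are $O_d(1)$ subsets, the lemma
follows.
\end{proof}

We now complete the proof of Theorem \ref{th:line}. Let
$\Delta=(2c_1/\varepsilon)^{\kappa_1}$ be as in the proof of Theorem
\ref{th:main}, and set
\[
 n_1:=\lceil c_3\Delta^2\rceil,\qquad
 J:=n_1+\lceil\log_d(c_2c_3\Delta)\rceil.
\]
Then $J\le(2/\varepsilon)^\kappa$ for some $\kappa=\kappa(d,D)$. By Lemma
\ref{th:normal} and Proposition \ref{th:key}, the set $\cE(D,X,d^{-J})$
is partitioned into $O(X^\varepsilon)$ classes. Let $\Sigma$ be the set
of values of $q$ on those classes on which $q$ is constant.

A member whose image under $q$ is not in $\Sigma$ is conjugate to
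$(f_a,s(a))$, where $\deg f\le\Delta$, $q\circ f$ is non-constant, and
$s$ satisfies \eqref{eq:tiny}. By the choice of $J$, the $n_1+1$ sections
$s,f(s),\ldots,f^{n_1}(s)$ all have canonical height at most $1/c_3$. By
Lemma \ref{th:count}, two of them coincide. Hence the orbit of $s(a)$ has
at most $n_1\le J$ points. \qed

\end{document}
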